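\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}
\title[Vlasov--Poisson--Boltzmann near vacuum]{Stability of vacuum for the Vlasov--Poisson--Boltzmann system without angular cut-off}
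\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Vlasov--Poisson--Boltzmann system on $\R^3$ without angular cut-off, for all $s\in(0,1)$, all $\gamma\in(-2,1]$ and both signs of the force. We prove that data close to vacuum launch a unique global classical solution, which scatters with a logarithmic correction. The same holds for data of any mass that expand fast enough. Without the field, we also show that traveling Maxwellians of any mass are stable for $\gamma\in(-2,1)$, a range that includes the hard inverse power laws.

The proof uses the asymmetric hierarchy of velocity weights that Chaturvedi introduced for the Landau equation. We run it through a maximum principle for second derivatives, so two derivatives of the data suffice.
\end{abstract}
\maketitle

\section{Introduction}
We study a density $f(t,x,v)\geq0$, with $t\ge 0$ and $x,v\in\R^3$, that evolves by
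\begin{equation}\label{e.vpb}
\partial_tf+v\cdot\nabla_xf+\chi E[f]\cdot\nabla_vf=Q(f,f),\qquad f(0)=f_{\ini}.
\end{equation}
Here $E[f]=\cK*\rho[f]$, $\rho[f]=\int f\dd v$ and $\cK(x)=x/(4\pi|x|^3)$. The force is repulsive for $\chi=1$, attractive for $\chi=-1$ and absent for $\chi=0$. The collision operator is
\[
Q(g,f)(v)=\int_{\R^3}\int_{\mathbb S^2}|v-v_*|^\gamma b(\cos\theta)\big(g(v_*')f(v')-g(v_*)f(v)\big)\dd\sigma\dd v_*,
\]
where $v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma$ and $\theta$ is the angle between $v-v_*$ and $\sigma$. After the usual symmetrization, $b$ is supported in $\theta\le\pi/2$. We assume that
\begin{equation}\label{e.kernel}
K^{-1}\theta^{-1-2s}\le \sin\theta\, b(\cos\theta)\le K\theta^{-1-2s},\qquad s\in(0,1),\qquad\gamma\in(-2,1].
\end{equation}
Inverse power laws have $\gamma=1-4s$, so all of those with $s<3/4$ are covered.

We measure functions in the norm
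\begin{equation}\label{e.norm}
\norm h_d:=\sum_{|\alpha|+|\beta|\le2}\big\lVert\jap x^4\jap v^{-|\alpha|}e^{d\jap v}\partial_x^\alpha\partial_v^\beta h\big\rVert_{L^\infty(\R^6)},
\end{equation}
taken in a frame that expands at a rate $A\geq1$. That is, we write
\begin{equation}\label{e.frame}
f(t,x,v)=A\,F(\tau,X,V),\qquad \tau=\frac{At}{1+At},\quad X=\frac x{1+At},\quad V=(1+At)v-Ax.
\end{equation}
In particular $f_{\ini}(x,v)=AF_{\ini}(x,v-Ax)$. We call a solution \emph{admissible} if it is non-negative and $C^1$, and for each $T<1$ there is $d>0$ with $\sup_{\tau\le T}\norm{F(\tau)}_d<\infty$.

\begin{theorem}\label{t.main}
Assume \eqref{e.kernel}, and let $\chi\in\{-1,0,1\}$ and $d_0>0$. There are $\eps_0,C>0$, depending only on $\gamma,s,K,d_0$, with the following property. Let $A\ge1$ and
\[
f_{\ini}(x,v)=AF_{\ini}(x,v-Ax)\geq0,\qquad \eps:=\norm{F_{\ini}}_{d_0}\le\eps_0.
\]
Then \eqref{e.vpb} has a unique global admissible solution. It satisfies $\norm{F(\tau)}_{9d_0/10}\le C\eps(1-\tau)^{-C\eps}$ and
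\begin{equation}\label{e.decay}
\norm{\rho[f](t)}_{L^\infty}\le\frac{C\eps A}{(1+At)^3},\qquad \norm{E[f](t)}_{L^\infty}\le\frac{C\eps A}{(1+At)^2}.
\end{equation}
Moreover, there is $f_\infty\ge0$ such that, with $\cE=\cK*\int f_\infty(x,\cdot)\dd x$,
\begin{equation}\label{e.scat}
f\big(t,\,x+tv-\chi\log(1+At)\,\cE(v),\,v\big)\longrightarrow f_\infty(x,v)\qquad\text{as }t\to\infty,
\end{equation}
pointwise and in $L^1(\R^6)$.
\end{theorem}

The case $A=1$ is the stability of vacuum. It applies whenever $f_{\ini}$ and its derivatives of order at most two are bounded by a small multiple of $e^{-2d_0(|x|+|v|)}$. Large $A$ gives large solutions: if $G\ge0$ and $\norm G_{d_0}<\infty$, then $G(x,v-Ax)$ launches a global solution for every $A\ge\max\{1,\norm G_{d_0}/\eps_0\}$. Its mass is $\iint G$, which is arbitrary, and the force may be attractive.

A \emph{traveling Maxwellian} is a function $\cM=\exp(-\mathfrak q(x-tv,v))$ that is Maxwellian in $v$ at each $(t,x)$, where $\mathfrak q$ is a quadratic polynomial with positive definite quadratic part. An example is $c\,e^{-|x-tv|^2-|v|^2}$ with any $c>0$. These functions solve \eqref{e.vpb} when $\chi=0$. Let $\widetilde\cM$ be the image of $\cM$ under \eqref{e.frame} with $A=1$.

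\begin{theorem}\label{t.max}
Assume \eqref{e.kernel} with $\gamma<1$. Let $\chi=0$, $A=1$, $d_0>0$, and let $\cM$ be any traveling Maxwellian. There are $\eps_1,C>0$ such that, if $f_{\ini}\ge0$ and $\eps:=\norm{F_{\ini}-\widetilde\cM(0)}_{d_0}\le\eps_1$, then \eqref{e.vpb} has a unique global admissible solution, and
\[
\sup_{\tau<1}\norm{F(\tau)-\widetilde\cM(\tau)}_{9d_0/10}\le C\eps.
\]
Moreover, for some function $f_\infty$,
\[
|f(t,x+tv,v)-f_\infty(x,v)|\le C\eps(1+t)^{-2-\gamma}\jap x^{-4}e^{-d_0\jap{v-x}/2}.
\]
\end{theorem}

To our knowledge, Theorem~\ref{t.main} is the first global result near vacuum for the Boltzmann equation without cut-off coupled to a Poisson field, for any $\gamma$ and $s$. Theorem~\ref{t.max} is new for $\gamma\in[0,1)$.

\subsection{Related works}
We describe the closest results and the ideas that we borrow.

\textbf{Vacuum with a field.} Illner--Shinbrot \cite{IS} proved the stability of vacuum for the cut-off Boltzmann equation, and Bardos--Degond \cite{BD} proved it for Vlasov--Poisson. Modified scattering for the latter is in \cite{CK,IPWW}. The coupled system with cut-off was treated by Guo \cite{Guo} and Duan--Yang--Zhu \cite{DYZ}; see also \cite{CL} for a relativistic model. Without cut-off, a screened field is considered in \cite{VYB}. For the Poisson field, Cao--Deng--Li \cite{CDL} raise the problem and expect stability for moderately soft potentials. Theorem~\ref{t.main} confirms this for $\gamma>-2$ and covers hard potentials too.

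\textbf{Vacuum without a field.} For the Landau equation, Luk \cite{Luk} treated $\gamma\in(-2,0)$ and Chaturvedi \cite{Ch22} treated $\gamma\in[0,1)$. For the non cut-off Boltzmann equation, Chaturvedi \cite{Ch21} treated $0<\gamma+2s<2$, with ten derivatives and Gaussian weights. He--Li \cite{HL} note that their method applies to vacuum for $\gamma\in(-2,0)$. When $\chi=0$, Theorem~\ref{t.main} adds the range $\gamma+2s\ge2$ and needs only two derivatives. Our weights differ from theirs, so the classes of data are not nested. For $\gamma\le-2$, which we do not treat, the collision rate is not integrable in time and the dynamics is different; see \cite{Li} for the Landau equation.

\textbf{Traveling Maxwellians.} Bardos--Gamba--Golse--Levermore \cite{BGGL} proved stability for small mass, with cut-off. He--Li \cite{HL} asked whether every traveling Maxwellian is stable without cut-off, and proved this for $\gamma\in(-2,0)$ with polynomial weights. Theorem~\ref{t.max} answers their question for $\gamma\in[0,1)$. For the local theory with hard potentials, under bounds on the hydrodynamic quantities, see \cite{LLX}.

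\textbf{Borrowed ideas.} Our starting point is Chaturvedi's local theory for the Landau equation \cite{Ch19}. There, a spatial derivative is charged one more power of $\jap v$ than a velocity derivative, and a decreasing exponential weight absorbs the remaining loss. That scheme draws on \cite{Luk,AMUXY}. The change of variables \eqref{e.frame} is of a classical type \cite{BI}. Versions of it are used for Boltzmann in \cite{HL} and for Vlasov--Poisson in \cite{FOPW}. Fast expansion as a source of large solutions is familiar in gas dynamics \cite{Se}. We use Carleman's representation and the cancellation of \cite{ADVW} together with a maximum principle, as Silvestre does in \cite{Si}. Combining Bernstein's method with Glaeser's inequality \cite{Gl} follows Oleinik's treatment of degenerate parabolic equations \cite{Ol}; see \cite{CDV} for Bernstein's method for non-local operators.

\subsection{Future directions}
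Two natural questions are not answered here.
\begin{enumerate}
\item \textbf{The endpoint in Theorem~\ref{t.max}.} At $\gamma=1$ our error terms grow as fast as the gain from the weight, and we absorb them only for small solutions. A large background should require coercivity of $Q$.
\item \textbf{Electromagnetic fields.} Maxwell's equations are not compatible with \eqref{e.frame}, so a magnetic coupling needs another way of capturing dispersion.
\end{enumerate}

\subsection{Paper organization}
Section~\ref{s.diff} explains the strategy and Section~\ref{s.not} fixes notation. Section~\ref{s.set} states the main estimate and reduces it to five error terms. Section~\ref{s.coef} bounds the coefficients, and Section~\ref{s.err} bounds the error terms. Both theorems are proved in Section~\ref{s.put}.

\section{Difficulties and proof strategy}\label{s.diff}
This section is informal and is not used in the proofs.

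\subsection{A finite time problem}
In the variables \eqref{e.frame}, time runs over $[0,1)$. Collisions carry the integrable factor $(1-\tau)^{1+\gamma}$, and the field carries the factor $(1-\tau)^{-1}$. No lower bound on the density is available, so we cannot rely on smoothing.

\subsection{A hierarchy of weights}
We treat $Q(G,\cdot)$ as a second order operator with coefficients of size $\jap v^{\gamma+2}$. A $v$-derivative on $G$ lowers this size by one power, but an $x$-derivative does not. Following \cite{Ch19}, we give $\nabla_x^a\nabla_v^{2-a}F$ the weight $\jap v^{-a}e^{d(\tau)\jap v}$. Every collision term then loses at most $\jap v^\gamma$, and the commutator with transport loses $\jap v$. The decrease of $d(\tau)$ pays for both.

\subsection{Why we work pointwise}
The terms $Q(\partial G,\partial F)$ have one derivative too many. We estimate at a maximum point of the weighted Hessian, where the top order term produces a negative quantity $-\Gamma$. We then bound the bad terms by $\Gamma^{1/2}$. For $\partial_vG$ this follows from an integration by parts in $v_*$, and for $\partial_xG$ from $G\geq0$. No Sobolev embedding is needed, and soft and hard potentials are handled together.

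\subsection{The field}
The factor $(1-\tau)^{-1}$ makes the norm of $F$ grow like a small power of $(1-\tau)^{-1}$. This is acceptable only if $E[F]$ stays bounded in $C^2$. We get that bound from the continuity equation, which contains neither the force nor the collisions.

\section{Notations and spaces}\label{s.not}
\textbf{Conventions.} We write $\jap v=(1+|v|^2)^{1/2}$, and $\partial^\mu$ denotes a derivative in $(x,v)$. Arrays carry the Euclidean norm. Constants in $\lesssim$ depend only on $\gamma,s,K,d_0$ unless stated otherwise.

\textbf{Parameters.} We set
\[
d_+=\tfrac{21}{20}d_0,\qquad \eta=\tfrac{80}{d_0},\qquad \nu=\tfrac14\min\{1,2+\gamma\},\qquad\kappa=\tfrac{\nu d_0}{20},
\]
and $d(\tau)=d_0-\frac{d_0}{20}\big(\tau+1-(1-\tau)^\nu\big)$. Then
\begin{equation}\label{e.d}
\tfrac9{10}d_0\le d(\tau)\le d_0,\qquad d'(\tau)=-\tfrac4\eta-\kappa(1-\tau)^{\nu-1}.
\end{equation}

\textbf{Auxiliary norms.} With $\Omega=(1+|x|^2+|v|^2)^{5/2}e^{d_+\jap v}$, let
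\[
[g]_k=\sum_{|\mu|\le k}\norm{e^{4d_0\jap v/5}\partial^\mu g}_{L^\infty},\qquad Z_k(g)=\sum_{|\mu|\le k}\norm{\Omega\,\partial^\mu g}_{L^\infty}.
\]
Note that $[g]_2\lesssim\norm g_{9d_0/10}$. We call $h$ \emph{regular} on $[0,T]$ if $Z_4(h)$ is bounded there, and $\partial^\mu h$ for $|\mu|\le3$ and $\partial_\tau\partial^\mu h$ for $|\mu|\le2$ are continuous.

\textbf{The hierarchy.} For $a=0,1,2$, let
\[
D_a=\nabla_x^a\nabla_v^{2-a}h,\qquad w_a=\jap{x/\eta}^4\Big(\frac\eta{\jap v}\Big)^ae^{d(\tau)\jap v},\qquad H_a=w_aD_a.
\]
Put $H=(H_0,H_1,H_2)$ and $Y(\tau)=\sup_{x,v}|H|$. If $h$ is regular, then $H$ is $C^1$ and tends to zero as $|(x,v)|\to\infty$, uniformly in $\tau$.

\begin{lemma}\label{l.equiv}
If $h$ is regular, then $Y(\tau)\lesssim\norm{h(\tau)}_{d(\tau)}\lesssim Y(\tau)$.
\end{lemma}
\begin{proof}
Only $\nabla_vh$, $\nabla_xh$ and $h$ need to be estimated. Integrate $D_0$, $D_1$ and then $\nabla_vh$ along the ray from $v$ to infinity. Use $\int_{|v|}^\infty\jap y^ae^{-d\jap y}\dd y\lesssim\jap v^ae^{-d\jap v}$.
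\end{proof}

\begin{lemma}\label{l.comp}
Let $U\ge0$ be $C^1$ on $[T_0,T]\times\R^6$ and tend to zero at infinity, uniformly in $\tau$. Let $c(\tau)$ be continuous. Suppose that $\partial_\tau U\le cU$ wherever $U(\tau,\cdot)$ attains a positive maximum. Then $\sup U(\tau)\le\sup U(T_0)\exp\int_{T_0}^\tau c$.
\end{lemma}
\begin{proof}
For $\delta>0$, the function $U\exp(-\int_{T_0}^\tau(c+\delta))$ cannot attain a positive maximum over $[T_0,T]\times\R^6$ at a time $\tau>T_0$. Let $\delta\to0$.
\end{proof}

\section{Set-up for the pointwise estimates}\label{s.set}
Put $R=1+At=(1-\tau)^{-1}$. The operator $\partial_t+v\cdot\nabla_x$ sends $\tau,X,V$ to $AR^{-2},R^{-2}V,0$. By scaling and Galilean invariance,
\begin{equation}\label{e.scale}
\rho[f]=AR^{-3}\rho[F],\qquad E[f]=AR^{-2}E[F],\qquad Q(f,f)=A^2R^{-3-\gamma}Q(F,F).
\end{equation}
From now on we write $(x,v)$ for $(X,V)$. Equation \eqref{e.vpb} becomes
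\begin{equation}\label{e.F}
\cT F=\lambda Q(F,F),\qquad \cT=\partial_\tau+A^{-1}v\cdot\nabla_x+\mathbf e\cdot\nabla_v,
\end{equation}
where $\lambda=(1-\tau)^{1+\gamma}$ and $\mathbf e=\chi(1-\tau)^{-1}E[F]$.

\textbf{The collision operator.} Let $r=\tan(\theta/2)\in(0,1]$ and define $m$ by $m(r)\dd r=2\pi\sin\theta\,b(\cos\theta)\dd\theta$. By \eqref{e.kernel}, $m(r)$ is comparable to $r^{-1-2s}$. Throughout,
\[
u=v-v_*,\qquad P=P_r=v+r|u|\omega,
\]
and $\fint$ is the average over unit vectors $\omega\perp u$. For a kernel $\Phi(u)b(\cos\theta)$ with $\Phi$ radial, Carleman's representation reads
\begin{equation}\label{e.carl}
Q(g,f)(v)=\int g(v_*)\int_0^1m(r)\fint\big[\Phi^{(r)}(u)f(P)-\Phi(u)f(v)\big]\dd r\dd v_*,
\end{equation}
where $\Phi^{(r)}(u)=(1+r^2)^{3/2}\Phi(\sqrt{1+r^2}\,u)$.

We recall the proof for bounded $m$. The gain term tested against $\varphi$ equals $\iiint g(v_*)f(v)\Phi\, b\,\varphi(v')$. Write $v-v_*=y\xi$ with $|\xi|=1$. Then $v'-v_*=y\cos(\theta/2)\zeta$, with $\zeta$ uniformly distributed among unit vectors at angle $\theta/2$ from $\xi$. The resulting measure on pairs $(\xi,\zeta)$ is symmetric. Taking $u=y\cos(\theta/2)\zeta$ as the new variable gives the Jacobian $(1+r^2)^{3/2}$ and $y\xi=u+r|u|\omega$, which is \eqref{e.carl}.

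For singular $m$, the average in $\omega$ is taken first. By Lemma~\ref{l.crude} below, \eqref{e.carl} then converges absolutely for the functions we consider. It is the limit of the cut-off operators, which is the usual meaning of $Q$.

\textbf{Regularized kernels.} Let $Q_n$ be the collision operator with
\[
m_n(r)=m(r)\Big(\frac{r}{r+1/n}\Big)^{1+2s},\qquad\Phi_n(u)=|u|^\gamma\jap{u/n}^{-\max\{\gamma,0\}},\qquad 1\le n\le\infty.
\]
Thus $Q_\infty=Q$, and $m_n$ is bounded for $n<\infty$. We often drop the index $n$. Put $\bar m(r)=\int_r^{1/4}m$. Since $m_n$ is comparable to $(r+1/n)^{-1-2s}$, we have $\bar m^2/m\lesssim(r+1/n)^{1-2s}$. Hence, uniformly in $n$ and for $j\le2$,
\begin{gather}
\int_0^1r^2m\dd r+\int_0^{1/4}\frac{\bar m^2}m\dd r\lesssim1,\label{e.m}\\
\Phi\le|u|^\gamma,\qquad|\nabla^j\Phi|\lesssim|u|^{-j}\Phi,\qquad|\Phi^{(r)}-\Phi|\lesssim r^2|u|^\gamma.\label{e.Phi}
\end{gather}
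With $I_r[f]=\fint(f(P_r)-f(v))$, we split $Q=\cS+\cN$, where
\begin{align*}
\cS(g,f)&=\int g(v_*)\Phi(u)\int_0^{1/4}m(r)I_r[f]\dd r\dd v_*,\\
\cN(g,f)&=\int g(v_*)\int_0^1m(r)\fint\big[(\Phi^{(r)}-1_{r\le1/4}\Phi)f(P)-1_{r>1/4}\Phi f(v)\big]\dd r\dd v_*.
\end{align*}
Using $u$ as the integration variable shows that $\cS$ and $\cN$ both obey the Leibniz rule in $x$ and $v$.

The following linear estimate is the core of the paper.

\begin{proposition}\label{p.main}
Let $n<\infty$, $A\geq 1$, $T<1$, and let $\mathbf e(\tau,\cdot)$ be a $C^2$ vector field. Let $G\ge0$ and $h$ be regular on $[0,T]$, with
\[
\cT h=\lambda\big(Q_n(G,h)+J\big).
\]
Then, at every point where $|H(\tau,\cdot)|$ attains its maximum,
\begin{equation}\label{e.main}
\tfrac12\partial_\tau|H|^2\le\Big(C\lambda[G]_2\jap v^\gamma-\kappa(1-\tau)^{\nu-1}\jap v+C\norm{\mathbf e}_{C^2}\Big)Y^2+C\lambda\norm J_{d(\tau)}Y.
\end{equation}
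The constant $C$ does not depend on $n$, $A$ or $T$.
\end{proposition}

We first deal with everything except the collisions.

\begin{lemma}\label{l.setup}
At a maximum point as in Proposition~\ref{p.main},
\[
\tfrac12\partial_\tau|H|^2\le\big(-\kappa(1-\tau)^{\nu-1}\jap v+C\norm{\mathbf e}_{C^2}\big)Y^2+C\lambda\norm J_{d(\tau)}Y+\lambda\sum_{i=1}^5T_i.
\]
Here $\sum_i T_i$ is the Leibniz expansion of $\sum_aH_a\cdot w_a\nabla_x^a\nabla_v^{2-a}Q_n(G,h)$, grouped as follows:
\begin{itemize}
\item $T_1=\sum_aH_a\cdot w_a\cS(G,D_a)$;
\item $T_2$ collects the terms $\cS(\partial_{v_i}G,\partial^\mu h)$ with $|\mu|=1$;
\item $T_3$ collects the terms $\cS(\partial_{x_i}G,\partial^\mu h)$ with $|\mu|=1$;
\item $T_4$ collects the terms $\cS(\partial^\mu G,h)$ with $|\mu|=2$;
\item $T_5$ collects all terms containing $\cN$.
\end{itemize}
\end{lemma}
\begin{proof}
At the maximum, $\frac12\partial_\tau|H|^2=H\cdot\cT H$ and $|H|=Y$. Also $\cT H_a=(\cT\log w_a)H_a+w_a\cT D_a$, and
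\[
\cT\log w_a\le\big(d'+\tfrac2\eta\big)\jap v+C|\mathbf e|.
\]
The commutator of the derivatives with $A^{-1}v\cdot\nabla_x$ is bounded by $2|D_1|$ for $a=0$ and by $|D_2|$ for $a=1$. It vanishes for $a=2$. Since $w_a/w_{a+1}=\jap v/\eta$, its contribution is at most
\[
\frac{\jap v}\eta\big(2|H_0||H_1|+|H_1||H_2|\big)\le\frac2\eta\jap vY^2.
\]
The commutator with $\mathbf e\cdot\nabla_v$ vanishes for $a=0$. It is bounded by $|\nabla\mathbf e||D_0|$ for $a=1$, and by $2|\nabla\mathbf e||D_1|+|\nabla^2\mathbf e||\nabla_vh|$ for $a=2$. By Lemma~\ref{l.equiv} it contributes at most $C\norm{\mathbf e}_{C^2}Y^2$. We conclude with \eqref{e.d}.
\end{proof}

\section{Estimates for the coefficients}\label{s.coef}
In this section $1\le n\le\infty$ and $0\le d\le d_+$. We use $|u|\le\jap v\jap{v_*}$, and the elementary bound
\begin{equation}\label{e.mom}
\int\jap{v_*}^ke^{3d_0|v_*|/4}\,e^{-4d_0\jap{v_*}/5}\,|u|^{\gamma}\dd v_*\lesssim_k\jap v^{\gamma},
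\end{equation}
which holds for any exponent $\gamma>-3$. The first lemma compares the weights at $v$ and at $P$.

\begin{lemma}\label{l.geom}
Let $p=e^{d(\jap v-\jap P)}$ and $q=\jap P/\jap v$.
\begin{enumerate}
\item For $r\le1$, we have $|v|\le|P|+|v_*|/\sqrt2$ and $p\le e^{3d_0|v_*|/4}$.
\item For $r\le1$, we have $q+q^{-1}\lesssim\jap{v_*}$, $|q-1|\le r\jap{v_*}$ and $\fint(q^2-1)\le r^2\jap{v_*}^2$.
\item For $r\le1/4$ and $k=1,2$, we have $p^k\le e^{3d_0|v_*|/4}$ and $\fint(p^k-1)\le Cr^2|v_*|^2e^{3d_0|v_*|/4}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\Pi$ be the plane spanned by $u$ and $\omega$. The vectors $v$ and $P$ have the same component normal to $\Pi$. Identify $\Pi$ with $\mathbb C$ so that $\omega=iu/|u|$. The components in $\Pi$ satisfy $(1+ir)v_\Pi=P_\Pi+ir(v_*)_\Pi$. Hence $|v_\Pi|\le|P_\Pi|+|v_*|/\sqrt2$, and the first claim follows. The second follows since $d_+/\sqrt2<3d_0/4$.

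(2) Use $|P-v|=r|u|$, part (1), and $\fint|P|^2=|v|^2+r^2|u|^2$.

(3) By convexity, $\jap P\ge\jap v+\ell$ with $\ell=r|u|(v\cdot\omega)/\jap v$. Clearly $\fint\ell=0$. Since $\omega\perp u$, we have $|u||v\cdot\omega|\le|u\times v|\le|v||v_*|$, so $|\ell|\le r|v_*|$. Now use $p^k\le e^{-kd\ell}$ and $e^z-1-z\le z^2e^{|z|}$, and note that $kdr\le d_+/2<3d_0/4$.
\end{proof}

Next we fix $v$ and regard $I_r[f]$ as a function of $u$. Let
\[
\osc_r[f]=\fint|\nabla f(P_r)-\nabla f(v)|.
\]

\begin{lemma}\label{l.mean}
Let $u\neq0$. If $f\in C^1$, then
\begin{equation}\label{e.osc}
|I_r[f]|\le|u|\int_0^r\osc_y[f]\dd y,\qquad|\nabla_uI_r[f]|\lesssim r\osc_r[f].
\end{equation}
If $f\in C^2$ and $j\le2$, then
\begin{equation}\label{e.taylor}
|\nabla_u^j(\Phi I_r[f])|\lesssim r^2|u|^{\gamma+2-j}\sup_{y\le r,\ \omega}|\nabla^2f(P_y)|.
\end{equation}
\end{lemma}
\begin{proof}
Since $\fint\omega=0$, we have $I_r=\int_0^r\fint|u|\omega\cdot(\nabla f(P_y)-\nabla f(v))\dd y$. This gives the first bound.

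Near a given direction, choose a smooth orthonormal frame $e_1(u),e_2(u)$ of $u^\perp$ that is homogeneous of degree zero. Put $z_\psi(u)=|u|(e_1\cos\psi+e_2\sin\psi)$. Then $I_r$ is the average over $\psi$ of $f(v+rz_\psi)-f(v)$. We have $|\nabla^jz_\psi|\lesssim|u|^{1-j}$, and every derivative of $z_\psi$ has mean zero in $\psi$. Therefore
\begin{align*}
\partial_iI_r&=r\fint\partial_iz_\psi\cdot(\nabla f(P)-\nabla f(v)),\\
\partial_i\partial_kI_r&=r\fint\partial_i\partial_kz_\psi\cdot(\nabla f(P)-\nabla f(v))+r^2\fint\nabla^2f(P)[\partial_iz_\psi,\partial_kz_\psi].
\end{align*}
The remaining bounds follow from these formulas and \eqref{e.Phi}.
\end{proof}

The next lemma shows that each velocity derivative on the coefficient gains one power of $\jap v$.

\begin{lemma}\label{l.crude}
Fix $x$.
\begin{enumerate}
\item If $|f|\le\jap v^ae^{-d\jap v}$ with $a\in\{0,1,2\}$, then $|\cN(g,f)|\lesssim[g]_0\jap v^{\gamma+a}e^{-d\jap v}$.
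\item If $|\nabla_v^2f|\le e^{-d\jap v}$ almost everywhere, then $|\cS(g,f)|\lesssim[g]_0\jap v^{\gamma+2}e^{-d\jap v}$.
\item If in addition $f\in C^2$, $|\beta|\le2$ and $[g]_{|\beta|}<\infty$, then
\[
|\cS(\partial_v^\beta g,f)|\lesssim[g]_0\jap v^{\gamma+2-|\beta|}e^{-d\jap v}.
\]
\end{enumerate}
In particular,
\begin{equation}\label{e.crude}
|Q_n(g,h)|\lesssim[g]_0\norm h_d\,\jap x^{-4}\jap v^{\gamma+2}e^{-d\jap v}.
\end{equation}
\end{lemma}
\begin{proof}
By Lemma~\ref{l.geom}, for all $y\le1$,
\[
\jap{P_y}^ae^{-d\jap{P_y}}\lesssim\jap{v_*}^ae^{3d_0|v_*|/4}\jap v^ae^{-d\jap v}.
\]
For (1), the coefficients of $f(P)$ and $f(v)$ in $\cN$ are $O(r^2|u|^\gamma)$ by \eqref{e.Phi}. Apply \eqref{e.m} and \eqref{e.mom}. For (2), use the first bound in \eqref{e.osc} and argue in the same way.

For (3), integrate by parts in $u$:
\begin{equation}\label{e.ibp}
\cS(\partial_v^\beta g,f)=\int_0^{1/4}m(r)\int g(v-u)\,\partial_u^\beta(\Phi I_r[f])\dd u\dd r.
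\end{equation}
By \eqref{e.taylor} and $\gamma>-2$, there is no boundary term at $u=0$. Now apply \eqref{e.taylor}, \eqref{e.m} and \eqref{e.mom}, with $|u|^{2-|\beta|}\le\jap v^{2-|\beta|}\jap{v_*}^2$.
\end{proof}

\begin{lemma}\label{l.field}
For every $l>0$,
\[
\norm{\cK*\varphi}_{L^\infty}\lesssim\norm{\jap x^2\varphi}_{L^\infty},\qquad\norm{\nabla(\cK*\varphi)}_{L^\infty}\lesssim l\norm{\nabla\varphi}_{L^\infty}+l^{-1}\norm{\jap x^2\varphi}_{L^\infty}.
\]
\end{lemma}
\begin{proof}
The first bound holds because $|x|^{-2}*\jap x^{-2}$ is bounded. For the second, split $\cK$ smoothly at $|x|\approx l$. The inner part has $L^1$ norm $O(l)$, and there we differentiate $\varphi$. The gradient of the outer part is $O(l^{-1}|x|^{-2})$.
\end{proof}

\section{Bounding error terms}\label{s.err}
In this section we are in the setting of Proposition~\ref{p.main}, and $(x,v)$ is a maximum point of $|H(\tau,\cdot)|$. We write $d=d(\tau)$ and $G_*=G(\tau,x,v_*)$. Define
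\[
\Delta_a=w_a(v)\big(D_a(P)-D_a(v)\big),\qquad\Gamma=\int G_*\Phi(u)\int_0^{1/4}m(r)\fint|\Delta|^2\dd r\dd v_*,
\]
where $\Delta=(\Delta_0,\Delta_1,\Delta_2)$. The quantity $\Gamma$ is non-negative because $G\geq 0$, and finite because $n<\infty$.

\begin{proposition}\label{p.T1}
We have $T_1\le-\frac14\Gamma+C[G]_2\jap v^\gamma Y^2$.
\end{proposition}
\begin{proof}
By definition, $T_1=\int G_*\Phi\int_0^{1/4}m\fint H\cdot\Delta$, where $H=H(v)$. We start from
\[
2H\cdot\Delta=|H+\Delta|^2-|H|^2-|\Delta|^2.
\]
With $p,q$ as in Lemma~\ref{l.geom}, we have $H_a+\Delta_a=pq^aH_a(P)$. Setting $\xi_a=1-q^{-2a}$, we get
\[
|H+\Delta|^2=p^2|H(P)|^2+\sum_a\xi_a|H_a+\Delta_a|^2.
\]
By maximality, $|H(P)|\le|H|=Y$. Hence $|2H_a+\Delta_a|\le(1+pq^a)Y$, and
\begin{align*}
\xi_a|H_a+\Delta_a|^2&=\xi_a|H_a|^2+\xi_a\Delta_a\cdot(2H_a+\Delta_a)\\
&\le\xi_a|H_a|^2+\tfrac12|\Delta_a|^2+\tfrac12\xi_a^2(1+pq^a)^2Y^2.
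\end{align*}
Altogether,
\[
2H\cdot\Delta\le-\tfrac12|\Delta|^2+(p^2-1)Y^2+\sum_a\xi_a|H_a|^2+\tfrac12\sum_a\xi_a^2(1+pq^a)^2Y^2.
\]
By concavity, $\xi_a\le a(q^2-1)$. By Lemma~\ref{l.geom}(2), $|\xi_a|\lesssim r\jap{v_*}^6$. Since $H_a$ does not depend on $\omega$, parts (2) and (3) of that lemma give
\[
2\fint H\cdot\Delta\le-\tfrac12\fint|\Delta|^2+Cr^2\jap{v_*}^{16}e^{3d_0|v_*|/4}Y^2.
\]
Integrate against $G_*\Phi m$ and use \eqref{e.m} and \eqref{e.mom}.
\end{proof}

\begin{proposition}\label{p.T23}
We have $|T_2|+|T_3|\lesssim\Gamma^{1/2}\big([G]_2\jap v^\gamma\big)^{1/2}Y$.
\end{proposition}
\begin{proof}
Consider a term of level $a$, and let $\varphi=\partial^\mu h$ be the first order derivative of $h$ that it contains. By Fubini's theorem,
\begin{equation}\label{e.fub}
\int_0^{1/4}m(r)\int_0^r\osc_y[\varphi]\dd y\dd r=\int_0^{1/4}\bar m(r)\osc_r[\varphi]\dd r.
\end{equation}

\emph{Case 1: the term is $\cS(\partial_{v_i}G,\varphi)$.} The entries of $\nabla_v\varphi$ are entries of $D_a$, so $w_a\osc_r[\varphi]\le\fint|\Delta_a|$. By \eqref{e.ibp}, \eqref{e.Phi}, \eqref{e.osc} and \eqref{e.fub},
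\begin{align*}
w_a|\cS(\partial_{v_i}G,\varphi)|&\lesssim\int G_*\Phi\int_0^{1/4}(rm+\bar m)\fint|\Delta_a|\dd r\dd v_*\\
&\le\Gamma^{1/2}\Big(\int G_*\Phi\dd v_*\Big)^{1/2}\Big(\int_0^{1/4}\frac{(rm+\bar m)^2}m\dd r\Big)^{1/2}.
\end{align*}
Now apply \eqref{e.m} and \eqref{e.mom}.

\emph{Case 2: the term is $\cS(\partial_{x_i}G,\varphi)$.} Here $a\ge1$, and the entries of $\nabla_v\varphi$ are entries of $D_{a-1}$. The hierarchy therefore pays for the extra factor $|u|$ in \eqref{e.osc}:
\[
w_a|u|\osc_r[\varphi]\le\frac{\eta|u|}{\jap v}\fint|\Delta_{a-1}|\lesssim\jap{v_*}\fint|\Delta_{a-1}|.
\]
A non-negative function $g$ on $\R^3$ satisfies $|\nabla g|^2\le2g\norm{\nabla^2g}_{L^\infty}$, by Taylor's formula. Applying this in $x$ at fixed $v_*$ gives
\[
|\nabla_xG_*|^2\lesssim G_*\,[G]_2\,e^{-4d_0\jap{v_*}/5}.
\]
By \eqref{e.osc}, \eqref{e.fub} and the Cauchy--Schwarz inequality,
\begin{align*}
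w_a|\cS(\partial_{x_i}G,\varphi)|&\lesssim\int|\nabla_xG_*|\jap{v_*}\Phi\int_0^{1/4}\bar m\fint|\Delta_{a-1}|\dd r\dd v_*\\
&\lesssim\Gamma^{1/2}\Big([G]_2\int\jap{v_*}^2e^{-4d_0\jap{v_*}/5}\Phi\dd v_*\Big)^{1/2}\Big(\int_0^{1/4}\frac{\bar m^2}m\dd r\Big)^{1/2}.
\end{align*}
Again \eqref{e.m} and \eqref{e.mom} apply. In both cases we finish with $|H_a|\le Y$.
\end{proof}

\begin{proposition}\label{p.T45}
We have $|T_4|+|T_5|\lesssim[G]_2\jap v^\gamma Y^2$.
\end{proposition}
\begin{proof}
A term of level $a$ in $T_4$ contains $\cS(\partial_v^\beta\partial_x^\alpha G,h)$ with $|\alpha|=a$ and $|\beta|=2-a$. Apply Lemma~\ref{l.crude}(3) with $g=\partial_x^\alpha G$. In a term of level $a$ in $T_5$, at most $a$ spatial derivatives fall on $h$, so Lemma~\ref{l.crude}(1) applies. In both cases the collision term is bounded by
\[
C[G]_2\norm h_d\jap x^{-4}\jap v^{\gamma+a}e^{-d\jap v}.
\]
By Lemma~\ref{l.equiv}, this is at most $C[G]_2\jap v^\gamma Y/w_a$.
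\end{proof}

\section{Putting everything together}\label{s.put}
\begin{proof}[Proof of Proposition~\ref{p.main}]
By Propositions~\ref{p.T1}--\ref{p.T45} and Young's inequality, $\sum_i T_i\le C[G]_2\jap v^\gamma Y^2$. Insert this into Lemma~\ref{l.setup}.
\end{proof}

We now solve the regularized problem.

\begin{lemma}\label{l.reg}
Let $n<\infty$ and $0\le F_{\ini}\in C_c^\infty$. Then \eqref{e.F}, with $Q_n$ in place of $Q$, has a non-negative solution on an interval $[0,T_n)\subset[0,1)$ that is regular on compact subintervals. Either $T_n=1$, or $[F]_0+\norm{\mathbf e}_{C^1}$ is unbounded on $[0,T_n)$.
\end{lemma}
\begin{proof}
In this proof, constants may depend on $n$ and on the distance of $\tau$ from $1$. Let $Q_n^\pm$ be the gain and loss terms. By Lemma~\ref{l.geom}(1), $\Omega(x,v)\lesssim\jap{v_*}^5e^{3d_0|v_*|/4}\Omega(x,P)$. Since $m_n$ is bounded and $\Phi_n\lesssim|u|^{\min\{\gamma,0\}}$, we get from \eqref{e.mom} and Lemma~\ref{l.field}
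\begin{equation}\label{e.bil}
Z_0(Q_n^\pm(g,f))\lesssim[g]_0Z_0(f),\qquad\norm{\nabla^iE[g]}_{L^\infty}\lesssim Z_i(g),\qquad|\cT\log\Omega|\lesssim1+|\mathbf e|.
\end{equation}
Starting from $F^0=F_{\ini}$, solve along characteristics
\[
\cT^kF^{k+1}+\lambda Q_n^-(F^k,F^{k+1})=\lambda Q_n^+(F^k,F^k),\qquad F^{k+1}(0)=F_{\ini},
\]
where $\cT^k$ carries the field of $F^k$. The iterates are non-negative. By \eqref{e.bil} and the Leibniz rule, they are bounded in $Z_4$ and contract in $Z_0$, on an interval whose length is controlled by $Z_4(F_{\ini})$. By interpolation and the equation, the limit is regular. The solution can be continued as long as $Z_4$ stays bounded.

Suppose that $[F]_0+\norm{\mathbf e}_{C^1}$ is bounded on $[0,T_n)$ with $T_n<1$. Then \eqref{e.bil} and Gr\"onwall's inequality bound $Z_0(F)$. For $1\le j\le4$, differentiating the equation $j$ times gives
\[
Z_j(F(\tau))\le Z_j(F_{\ini})+C\int_0^\tau\big(1+\norm{\mathbf e}_{C^1}+Z_{j-1}(F)\big)Z_j(F).
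\]
Indeed, in each collision term one factor has at most $j-1$ derivatives, and so does the factor multiplying $\nabla^i\mathbf e$ for $i\ge2$. By induction $Z_4(F)$ is bounded, and the solution continues.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
We may assume $\eps>0$ in the construction. Mollify $F_{\ini}$ at scale $1/n$ and cut it off at radius $n$. This gives $0\le F^n_{\ini}\in C_c^\infty$ with $\norm{F^n_{\ini}}_{d_0}\lesssim\eps$, converging to $F_{\ini}$ locally uniformly. Let $F_n$ be the solution from Lemma~\ref{l.reg}.

\emph{Step 1: bounds on the field.} Write $F=F_n$, and let $Y$ be associated with $h=F$. We have $Y(0)\le C_1\eps$ with $C_1\lesssim1$. Assume that on some interval $[0,T]\subset[0,T_n)$,
\begin{equation}\label{e.boot}
Y(\tau)\le2C_1\eps(1-\tau)^{-\nu}.
\end{equation}
Write $\rho=\rho[F]$ and $E=E[F]$. Since $Q_n$ conserves mass, $\partial_\tau\rho=-A^{-1}\nabla_x\cdot\int vF\dd v$. By Lemma~\ref{l.equiv}, for $\tau\le\tau'\le T$,
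\begin{equation}\label{e.rho}
\sum_{i=0,1}\norm{\jap x^4\nabla^i(\rho(\tau')-\rho(\tau))}_{L^\infty}\lesssim\eps(1-\tau)^{1-\nu},\qquad\norm{\nabla^2\rho(\tau)}_{L^\infty}\lesssim\eps(1-\tau)^{-\nu}.
\end{equation}
In particular $\rho\lesssim\eps\jap x^{-4}$. By Lemma~\ref{l.field},
\begin{equation}\label{e.E}
\norm{E(\tau)}_{C^1}\lesssim\eps,\qquad\norm{E(\tau')-E(\tau)}_{C^1}\lesssim\eps(1-\tau)^{1-\nu}.
\end{equation}
For the second derivatives, put $\tau_k=\min\{\tau,1-2^{-k}\}$. Apply the second bound of Lemma~\ref{l.field} to $\varphi=\nabla(\rho(\tau_{k+1})-\rho(\tau_k))$ with $l=2^{-k/2}$. By \eqref{e.rho},
\[
\norm{\nabla^2(E(\tau_{k+1})-E(\tau_k))}_{L^\infty}\lesssim\eps\big(2^{-k/2}2^{k\nu}+2^{k/2}2^{-k(1-\nu)}\big)\lesssim\eps2^{-k/4}.
\]
Summing over $k\geq 0$ gives $\norm{E(\tau)}_{C^2}\lesssim\eps$.

\emph{Step 2: closing the bootstrap.} Apply Proposition~\ref{p.main} with $G=h=F$ and $J=0$. By \eqref{e.boot} and $2\nu\le2+\gamma$,
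\[
\lambda[F]_2\jap v^\gamma\lesssim\eps(1-\tau)^{1+\gamma-\nu}\jap v\le\eps(1-\tau)^{\nu-1}\jap v.
\]
For small $\eps_0$, the term with $\kappa$ in \eqref{e.main} absorbs this. What remains is $\partial_\tau|H|^2\le C\eps(1-\tau)^{-1}|H|^2$ at maximum points. Lemma~\ref{l.comp} gives
\begin{equation}\label{e.Y}
Y(\tau)\le C_1\eps(1-\tau)^{-C\eps}.
\end{equation}
This improves \eqref{e.boot} once $C\eps_0\le\nu$. Since $Y$ is continuous, \eqref{e.Y} holds on $[0,T_n)$. By Lemma~\ref{l.reg}, $T_n=1$.

\emph{Step 3: the limit $n\to\infty$.} Fix $T<1$. On $[0,T]$, the $F_n$ are bounded in $\norm\cdot_{9d_0/10}$. By \eqref{e.crude} and the equation, $\partial_\tau F_n$ is bounded too. A diagonal subsequence therefore converges locally uniformly, together with its gradient in $(x,v)$, to some $F\ge0$. The limit inherits the bound on $\norm\cdot_{9d_0/10}$ from \eqref{e.Y}, as well as \eqref{e.rho}, \eqref{e.E} and the conservation of mass.

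We have $E[F_n]\to E[F]$ pointwise. The integrands of $\cS$ and $\cN$ are dominated by $Cr^2m_\infty(r)|u|^\gamma\jap u^2e^{-9d_0\jap{v-u}/10}$, so $Q_n(F_n,F_n)\to Q(F,F)$ pointwise. The same domination shows that $Q(F,F)$ is continuous. Hence $F$ is a $C^1$ solution of \eqref{e.F}. The decay estimates \eqref{e.decay} follow from \eqref{e.scale}.

\emph{Step 4: uniqueness.} This step uses no smallness. Let $F_1,F_2$ be admissible solutions with the same data, and fix $T<1$. Rename the exponent so that both are bounded in $\norm\cdot_{d_0}$ on $[0,T]$. Constants may now depend on these bounds and on $T$. The difference $h=F_1-F_2$ solves
\[
\cT_1h=\lambda Q(F_1,h)+\lambda Q(h,F_2)-(\mathbf e_1-\mathbf e_2)\cdot\nabla_vF_2,
\]
where $\cT_1$ carries the field $\mathbf e_1$ of $F_1$.

Suppose that $h(\tau_0)=0$. Let $w=\jap x^2e^{\tilde d\jap v}$ with $\tilde d=\frac9{10}d_0-\kappa'(\tau-\tau_0)$, and consider the times at which $\tilde d\ge\frac45d_0$. Then $U=(wh)^2$ is $C^1$ and tends to zero at infinity. Take a point where $U(\tau,\cdot)$ has a positive maximum $N^2$. Say $h>0$ there; the other sign is symmetric.

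By maximality, $h(P)-h(v)\le(p-1)h(v)$, with $p$ defined using $\tilde d$. Since $F_1\ge0$, Lemma~\ref{l.geom}(3) and Lemma~\ref{l.crude}(1) give $wQ(F_1,h)\le C\jap v^\gamma N$. Next, $[h]_0\le N$, so \eqref{e.crude} with $d=d_0$ gives $w|Q(h,F_2)|\le CN$. Lemma~\ref{l.field} gives $w|\mathbf e_1-\mathbf e_2||\nabla_vF_2|\le CN$. Finally, $\cT_1\log w\le(C-\kappa')\jap v$.

For large $\kappa'$ we get $\partial_\tau U\le0$ at this point. By Lemma~\ref{l.comp}, $h=0$ for a time $d_0/(10\kappa')$ after $\tau_0$. Iterating covers $[0,T]$.

\emph{Step 5: modified scattering.} By \eqref{e.E}, $E[F](\tau)$ converges in $C^1$ to some $E_\infty$, with error $O(\eps(1-\tau)^{1-\nu})$. Let $L=-\log(1-\tau)$ and
\[
\widehat F(\tau,x,v)=F\big(\tau,x,v+\chi LE_\infty(x)\big).
\]
Then $\partial_\tau\widehat F$ is the value at the shifted point of
\[
-A^{-1}v\cdot\nabla_xF+\chi(1-\tau)^{-1}(E_\infty-E[F])\cdot\nabla_vF+\lambda Q(F,F).
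\]
By \eqref{e.boot} and \eqref{e.crude}, this expression is bounded by
\[
C\eps\big((1-\tau)^{-2\nu}+(1-\tau)^{1+\gamma-2\nu}\big)\jap x^{-4}e^{-4d_0\jap v/5}.
\]
The shift costs a factor $e^{C\eps L}\le(1-\tau)^{-\nu}$. Since $4\nu\le\min\{1,2+\gamma\}$, we get $|\partial_\tau\widehat F|\lesssim\eps(1-\tau)^{\nu-1}\jap x^{-4}e^{-4d_0\jap v/5}$. So there is a continuous $F_\infty\ge0$ with
\begin{equation}\label{e.rate}
|\widehat F(\tau)-F_\infty|\lesssim\eps(1-\tau)^\nu\jap x^{-4}e^{-4d_0\jap v/5}.
\end{equation}
As $\rho[\widehat F]=\rho[F]$, the function $F_\infty$ has the same mass as $F$, and $E_\infty=E[F_\infty]$.

We return to the original variables, in which $L=\log(1+At)$. Set $f_\infty(x,v)=AF_\infty(v/A,v-Ax)$. It has the same mass as $f$, and scaling gives $\cE(v)=A^{-1}E_\infty(v/A)$. The left side of \eqref{e.scat} equals
\[
A\widehat F\Big(\tau,\ X,\ v-Ax+\chi L\big(E_\infty(v/A)-E_\infty(X)\big)\Big),\qquad X=\frac{x+tv-\chi L\cE(v)}{1+At}.
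\]
For fixed $(x,v)$ we have $X-v/A=O((1+L)/(1+At))$, and $E_\infty$ is Lipschitz. Hence \eqref{e.rate} gives pointwise convergence in \eqref{e.scat}. The functions are non-negative and have equal mass, so Scheff\'e's lemma gives convergence in $L^1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.max}]
Here $\mathbf e=0$, and constants may depend on $\cM$. We may assume $\eps>0$. From \eqref{e.frame},
\[
\widetilde\cM(\tau,x,v)=\exp\big(-\mathfrak q(x-\tau v,\ x+(1-\tau)v)\big).
\]
The linear map in the argument has determinant one. So $\widetilde\cM$ and all its derivatives decay like Gaussians, uniformly for $\tau\in[0,1]$. Also $\cT\widetilde\cM=0$, and $Q_n(\widetilde\cM,\widetilde\cM)=0$ for every $n$.

Define $F_n$ as in the previous proof and put $h=F_n-\widetilde\cM$. For large $n$ we have $\norm{h(0)}_{d_0}\lesssim\eps$. Moreover,
\[
\cT h=\lambda\big(Q_n(F_n,h)+J\big),\qquad J=Q_n(h,\widetilde\cM).
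\]
The Leibniz rule and \eqref{e.crude} with $d=d_+$ give $\norm J_{d(\tau)}\lesssim[h]_2\lesssim Y$.

As long as $Y\le1$, we have $[F_n]_2\lesssim1$. Since $\gamma<1$ and $\lambda\le(1-\tau)^{\nu-1}$,
\[
C\lambda[F_n]_2\jap v^\gamma-\kappa(1-\tau)^{\nu-1}\jap v\le C'(1-\tau)^{\nu-1}\qquad\text{for all }v.
\]
The right side is integrable on $[0,1)$. Proposition~\ref{p.main} with $G=F_n$ and Lemma~\ref{l.comp} therefore give $Y(\tau)\le C\eps$. For small $\eps_1$ this closes the bootstrap, and $T_n=1$ by Lemma~\ref{l.reg}. Steps 3 and 4 above give a unique admissible solution $F$ with the stated bound.

Finally, in the original variables $f(t,x+tv,v)=F(\tau,x+\tau V,V)$ with $V=v-x$. Its $\tau$-derivative is $\lambda Q(F,F)$, evaluated at the same point. With $h=F-\widetilde\cM$, we have $Q(F,F)=Q(F,h)+Q(h,\widetilde\cM)$. By \eqref{e.crude}, this is bounded by
\[
C\eps\jap{x+\tau V}^{-4}e^{-4d_0\jap V/5}\lesssim\eps\jap x^{-4}e^{-d_0\jap V/2}.
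\]
Since $\int_\tau^1\lambda=(1+t)^{-2-\gamma}/(2+\gamma)$, the scattering estimate follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ADVW} R. Alexandre, L. Desvillettes, C. Villani, B. Wennberg, \emph{Entropy dissipation and long-range interactions}, Arch. Ration. Mech. Anal. 152 (2000).
\bibitem{AMUXY} R. Alexandre, Y. Morimoto, S. Ukai, C.-J. Xu, T. Yang, \emph{Regularizing effect and local existence for the non-cutoff Boltzmann equation}, Arch. Ration. Mech. Anal. 198 (2010).
\bibitem{BD} C. Bardos, P. Degond, \emph{Global existence for the Vlasov--Poisson equation in 3 space variables with small initial data}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 2 (1985).
\bibitem{BGGL} C. Bardos, I. Gamba, F. Golse, C. D. Levermore, \emph{Global solutions of the Boltzmann equation over $\R^D$ near global Maxwellians with small mass}, Comm. Math. Phys. 346 (2016).
\bibitem{BI} A. V. Bobylev, N. Kh. Ibragimov, \emph{Relationships between the symmetry properties of the equations of gas kinetics and hydrodynamics}, Mat. Model. 1 (1989).
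\bibitem{CDV} X. Cabr\'e, S. Dipierro, E. Valdinoci, \emph{The Bernstein technique for integro-differential equations}, Arch. Ration. Mech. Anal. 243 (2022).
\bibitem{CDL} C. Cao, D. Deng, X. Li, \emph{The Vlasov--Maxwell--Boltzmann/Landau system with polynomial perturbation near Maxwellian}, arXiv:2312.15510.
\bibitem{CL} C. Cao, X. Li, \emph{Global stability of vacuum for the relativistic Vlasov--Maxwell--Boltzmann system}, arXiv:2601.04018.
\bibitem{Ch19} S. Chaturvedi, \emph{Local existence for the Landau equation with hard potentials}, arXiv:1910.11866.
\bibitem{Ch21} S. Chaturvedi, \emph{Stability of vacuum for the Boltzmann equation with moderately soft potentials}, arXiv:2005.12257.
\bibitem{Ch22} S. Chaturvedi, \emph{Stability of vacuum for the Landau equation with hard potentials}, Probab. Math. Phys. 3 (2022).
\bibitem{CK} S.-H. Choi, S. Kwon, \emph{Modified scattering for the Vlasov--Poisson system}, Nonlinearity 29 (2016).
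\bibitem{DYZ} R. Duan, T. Yang, C. Zhu, \emph{Boltzmann equation with external force and Vlasov--Poisson--Boltzmann system in infinite vacuum}, Discrete Contin. Dyn. Syst. 16 (2006).
\bibitem{FOPW} P. Flynn, Z. Ouyang, B. Pausader, K. Widmayer, \emph{Scattering map for the Vlasov--Poisson system}, Peking Math. J. 6 (2023).
\bibitem{Gl} G. Glaeser, \emph{Racine carr\'ee d'une fonction diff\'erentiable}, Ann. Inst. Fourier 13 (1963).
\bibitem{Guo} Y. Guo, \emph{The Vlasov--Poisson--Boltzmann system near vacuum}, Comm. Math. Phys. 218 (2001).
\bibitem{HL} L.-B. He, W.-W. Li, \emph{Global stability and scattering theory for non-cutoff Boltzmann equation with soft potentials in the whole space: weak collision regime}, arXiv:2309.01496.
\bibitem{IS} R. Illner, M. Shinbrot, \emph{The Boltzmann equation: global existence for a rare gas in an infinite vacuum}, Comm. Math. Phys. 95 (1984).
\bibitem{IPWW} A. Ionescu, B. Pausader, X. Wang, K. Widmayer, \emph{On the asymptotic behavior of solutions to the Vlasov--Poisson system}, Int. Math. Res. Not. (2022).
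\bibitem{LLX} H.-G. Li, W.-X. Li, C.-J. Xu, \emph{Local well-posedness for the Boltzmann equation with hard potentials}, arXiv:2602.19148.
\bibitem{Li} X. Li, \emph{Leafwise thermalization near vacuum for the inhomogeneous Landau equation with very soft and Coulomb potentials}, arXiv:2611.18962.
\bibitem{Luk} J. Luk, \emph{Stability of vacuum for the Landau equation with moderately soft potentials}, Ann. PDE 5 (2019).
\bibitem{Ol} O. A. Oleinik, \emph{On the smoothness of solutions of degenerate elliptic and parabolic equations}, Dokl. Akad. Nauk SSSR 163 (1965).
\bibitem{Se} D. Serre, \emph{Solutions classiques globales des \'equations d'Euler pour un fluide parfait compressible}, Ann. Inst. Fourier 47 (1997).
\bibitem{Si} L. Silvestre, \emph{A new regularization mechanism for the Boltzmann equation without cut-off}, Comm. Math. Phys. 348 (2016).
\bibitem{VYB} Zhu and coauthors, \emph{The Vlasov--Yukawa--Boltzmann system without angular cutoff near vacuum}, as cited in X. Hu, S. Liu, H. Peng, Y. Zhou, arXiv:2604.04526.
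\end{thebibliography}

\end{document}
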